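\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pb}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ntop}{N^{\mathrm{top}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\gr}{gr}
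\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The combinatorial range of torsion in LCS quotients]{Fundamental groups of arrangements and the exact combinatorial range of torsion in the lower central series quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a subfield of $\CC$, let $p$ be a prime, and put $d=[K(\zeta_p):K]$. For line arrangements defined over $K$, we prove that the $p$-torsion of the $k$-th lower central series quotient of the fundamental group of the complement is determined by the intersection lattice if and only if $k\leq d+2$. For each $k\geq d+3$ we construct a lattice-isomorphic pair whose first $k-1$ quotients agree and whose $k$-th quotients have different $p$-torsion. No computer calculation is used.
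\end{abstract}

\maketitle

\section*{Introduction}

Let $G_\A$ be the fundamental group of the complement of a complex line arrangement $\A$, and let $\gr_k(G_\A)$ be the $k$-th quotient of its lower central series (LCS). By Rybnikov's example~\cite{Ryb}, the intersection lattice of $\A$ does not determine $G_\A$. It does determine the rank of each $\gr_k(G_\A)$, by Kohno~\cite{Koh} and Falk~\cite{Fal}. Suciu~\cite{Suc01} found that these groups can have torsion, and raised the following question.

\begin{pb}[Suciu]\label{pb:Suciu}
Does the intersection lattice determine the torsion of $\gr_k(G_\A)$?
\end{pb}

Artal Bartolo, Guerville-Ball\'e and Viu-Sos~\cite{AGV} showed that it does not. They gave two lattice-isomorphic arrangements of $13$ lines over $\QQ$ for which, by a computer calculation, $\gr_4$ and $\gr_5$ differ by a summand $\ZZ/2$. Porter and Suciu~\cite{PoS} then proved that $\gr_3(G_\A)$ is always combinatorial. More recently, Suciu~\cite{Suc26} showed that Galois conjugate arrangements have the same LCS quotients, so that arithmetic Zariski pairs such as that of~\cite{ACGM} give no further examples. He also separated Rybnikov's groups by their pro-$3$ completions, although their LCS quotients agree through degree~$5$. As far as we know, no difference in torsion has been found for an odd prime, or in a degree $k\geq6$. This leaves a finer problem.

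\begin{pb}\label{pb:range}
For which primes $p$ and degrees $k$ is the $p$-torsion of $\gr_k(G_\A)$ combinatorial? Does the answer change for real or for rational arrangements?
\end{pb}

We solve Problem~\ref{pb:range} over every field $K\subset\CC$. By Theorem~\ref{thm:main}, among arrangements defined over $K$, \emph{the $p$-torsion of $\gr_k(G_\A)$ is combinatorial if and only if $k\leq[K(\zeta_p):K]+2$.} So it fails to be combinatorial exactly in the following degrees.
\[
\begin{array}{c|ccc}
 & K=\CC & K=\RR & K=\QQ\\ \hline
p=2 & k\geq4 & k\geq4 & k\geq4\\
p\text{ odd} & k\geq4 & k\geq5 & k\geq p+2
\end{array}
\]
In each of these degrees, our pair of arrangements has isomorphic quotients in all lower degrees. The non-combinatoriality proved in~\cite{AGV} is the case $K=\QQ$, $p=2$, $k\in\{4,5\}$.

The positive half of the theorem is a short argument with Galois weights. The same idea was used by Cirici and Horel~\cite{CH} to prove the vanishing of Massey products modulo $p$; Matei~\cite{Mat} had shown that such products need not vanish for arrangements. Most of the paper is devoted to the negative half. We build an arrangement of rank $k$ from generic bases placed at the vertices of a cell complex, and we twist it by a flat bundle over a lens space. The twist preserves the combinatorics. However, a certain $2$-sphere in the complement of a subarrangement lifts to the untwisted complement and, even up to commutators of length $k+1$, does not lift to the twisted one. This produces an extra relation in degree $k$.

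Section~\ref{sec:LCS} contains the algebra. It uses a variant of the Stallings spectral sequence~\cite{Sta,PS10}, together with the decomposition by flats familiar from~\cite{PS06}. Section~\ref{sec:degree} defines an integer invariant of spheres. Section~\ref{sec:examples} gives the examples and the main results; the obstruction there is a Borsuk--Ulam argument in the spirit of~\cite{Dol}. The required spheres are constructed in the Appendix.

\medskip
\noindent\textbf{Conventions.} An \emph{arrangement} is a finite set $\A\subset\PP(E)$, for a complex vector space $E$. Each $\alpha\in\A$ defines a hyperplane of $E^*$. We write $M(\A)\subset E^*$ for the complement and $G_\A=\pi_1(M(\A))$. When $\dim E=3$ this is a line arrangement in $\PP(E^*)$. Passing to the projective complement removes a direct factor $\ZZ$ from $G_\A$, which does not affect $\gr_k$ for $k\geq2$. The arrangement is \emph{defined over $K$} if each of its points is. Its \emph{combinatorics} is the set of its flats of rank two. We write $\gamma_nG$ for the LCS of a group $G$, and $\ZZ_p$ for the $p$-adic integers.

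\section{Fundamental group of the complement and its LCS quotients}\label{sec:LCS}

\subsection{The holonomy Lie ring}

A linear surjection $\pi\colon E\to W$ with $\dim W\geq3$ is \emph{generic} for $\A$ if it sends every subset of rank $r$ to a set of rank $\min(r,\dim W)$. Then $M(\pi\A)=M(\A)\cap W^*$, and the inclusion into $M(\A)$ is bijective on $\pi_1$ and surjective on $\pi_2$~\cite{HL}. In particular, an arrangement over $K$ has the same group and combinatorics as some line arrangement over $K$. We also use Randell's theorem~\cite{Ran89}: along a path of arrangements with constant matroid, the complements form a locally trivial fibration.

The space $M(\A)$ is homotopy equivalent to a \emph{minimal} CW complex, that is, one with $b_i(M(\A))$ cells in each dimension $i$~\cite{DP,Ran02}. Let $P$ be its $2$-skeleton, and let $F=\pi_1(P^1)$ be the free group of its $1$-skeleton. The group $H_1=H_1(P)$ has a basis of meridians $x_\alpha$. The group $H_2=H_2(P)$ embeds in $\bigwedge^2H_1=\gr_2F$ as the direct sum, over the flats $\ell$ of rank two, of the spans of the elements $[x_\alpha,\sum_{\beta\in\ell}x_\beta]$, $\alpha\in\ell$.

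Let $\ff=\gr F$ be the free Lie ring on $H_1$, and $\rr$ the ideal generated by $H_2$. The \emph{holonomy Lie ring} $\hh=\ff/\rr$ depends only on the combinatorics. It surjects onto $\gr G_\A$, and the kernel $N_k(\A)$ in degree $k$ is finite~\cite{Koh}. Hence
\begin{equation}\label{eq:order}
|\Tors\gr_k(G_\A)|=|\Tors\hh_k|\,/\,|N_k(\A)|.
\end{equation}

\subsection{The combinatorial range}

\begin{propo}\label{prop:range}
Let $\A$ be defined over $K$, and put $d=[K(\zeta_p):K]$. If $k\leq d+2$, then $\hh_k\otimes\ZZ_p\to\gr_k(G_\A)\otimes\ZZ_p$ is an isomorphism.
\end{propo}

\begin{proof}
We may assume $k\geq3$. The profinite completion of $G_\A$ is the geometric \'etale fundamental group of a variety with a $K$-point~\cite{SGA}. So $\operatorname{Gal}(\overline K/K)$ acts on the pro-$p$ completion $\widehat G=\widehat F/R$. Each hyperplane is defined over $K$, so the action on $H_1\otimes\ZZ_p$ is the cyclotomic character. Thus some automorphism of $\widehat G$ acts on $H_1\otimes\ZZ_p$ by a scalar $\lambda$ whose order modulo $p$ is $d$. Lift it to an endomorphism $\varphi$ of $\widehat F$. Then $\varphi$ preserves $R$ and acts on $\gr_n\widehat F$ by $\lambda^n$.

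Put $R_2=R$ and $R_{n+1}=[\widehat F,R_n]$ (closed subgroups). The relators generate $R_2/R_3$ and are independent in $\gr_2\widehat F$, so $R_2/R_3$ embeds in $\gr_2\widehat F$. It follows that $R\cap\gamma_3\widehat F=R_3$, and that $\varphi$ acts on $R_n/R_{n+1}$ by $\lambda^n$.

For $3\leq n\leq k$, let $J_n$ be the image of $R_n\cap\gamma_k\widehat F$ in $\gr_k\widehat F$. Then $J_k=\rr_k\otimes\ZZ_p$, and $J_3$ is the kernel of the map to $\gr_k\widehat G=\gr_k(G_\A)\otimes\ZZ_p$. For $n<k$, the group $J_n/J_{n+1}$ is a subquotient of both $R_n/R_{n+1}$ and $\gr_k\widehat F$. It is therefore killed by $\lambda^{k-n}-1$, which is a unit because $0<k-n<d$. Hence $J_3=J_k$.
\end{proof}

\subsection{Decomposition by flats}

Let $\Pi=\Pi(\A)=\pi_2(P,P^1)$, with its $F$-action and its boundary map $\partial\colon\Pi\to F$. The cokernel of $\partial$ is $G_\A$ and its kernel is $\pi_2(P)$. Put $\Pi_2=\Pi$, and let $\Pi_{n+1}$ be generated by the elements $(f\cdot u)u^{-1}$ with $f\in F$, $u\in\Pi_n$. Conjugation by $u$ is the action of $\partial u$, so this is a central series. We have $\partial\Pi_n\subset\gamma_nF$, and $\Pi_2/\Pi_3=H_2$ by the Hurewicz theorem. Thus $\Pi_n/\Pi_{n+1}$ is a quotient of
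\[
\pp_n=H_1^{\otimes(n-2)}\otimes H_2.
\]
We call $a\in\pp_n$ a \emph{leading term} of $u\in\Pi_n$ if it maps to the class of $u$.

For $2\leq n\leq m$, let $D_{n,m}(\A)\subset\pp_n\oplus\ff_m$ be the group of pairs $(a,b)$ such that $a$ is a leading term of some $u\in\Pi_n$ with $\partial u\in\gamma_mF$ of class $b$. For such a linear relation $D$, write $\dom D$ and $\im D$ for its two projections, $\ker D=\{a\mid(a,0)\in D\}$, and $\ind D=\{b\mid(0,b)\in D\}$. The following properties hold.
\begin{enumerate}
\item[(D1)] $D_{n,n}$ is the graph of the bracket map $\pp_n\to\ff_n$, whose image is $\rr_n$.
\item[(D2)] If $n<m$, then $\dom D_{n,m}=\ker D_{n,m-1}$ and $\ind D_{n,m}=\im D_{n+1,m}$.
\item[(D3)] $\gr_m(G_\A)=\ff_m/\im D_{2,m}$ and $N_m(\A)=\im D_{2,m}/\rr_m$.
\item[(D4)] A homomorphism $G_\A\to G_{\A'}$ sends $D_{n,m}(\A)$ into $D_{n,m}(\A')$, by a map which depends only on its effect on $H_1$.
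\end{enumerate}
The first three restate the definitions. For the last, realize the homomorphism by a cellular map of $2$-complexes and use $H_2\subset\bigwedge^2H_1$.

Now let $\M$ be a simple matroid on the set $\A$ with the same flats of rank two as $\A$. Its other flats may differ from those of $\A$. The groups $\pp_n$, $\ff_n$, $\rr_n$, $\hh_n$ are graded by the flats $Z$ of $\M$: a monomial has degree $Z$ if its letters span $Z$. We denote the $Z$-component by a superscript. Only flats of rank at most $n$ occur in degree $n$. Write $\A_Z$ for the subarrangement indexed by $Z$.

We say that $\A$ is \emph{split} for $\M$ if, for every flat $Z$, some homomorphism $G_{\A_Z}\to G_\A$ induces the natural inclusion on $H_1$.

\begin{lem}\label{lem:split}
A realization of $\M$ is split, and so are its generic projections. If $\A$ is split, then $D_{n,m}(\A)=\bigoplus_ZD_{n,m}(\A_Z)^Z$.
\end{lem}

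\begin{proof}
In a realization, take a small ball around a point which lies exactly on the hyperplanes of $Z$. Its intersection with $M(\A)$ is homotopy equivalent to $M(\A_Z)$, which gives the required homomorphism. A generic projection does not change the groups.

If $\A$ is split, the composite $G_\A\to G_{\A_Z}\to G_\A$ acts as the projection onto the sum of the components $Z'\leq Z$. By (D4) and M\"obius inversion, $D_{n,m}(\A)$ is graded. The two homomorphisms identify its $Z$-component with that of $D_{n,m}(\A_Z)$.
\end{proof}

Suppose that $\M$ has rank $k$, with top flat $\hat1$. Put
\[
\Ntop(\A)=N_k(\A)\cap\hh_k^{\hat1},\qquad \Omega(\A)=\{u\in\Pi(\A)\mid\partial u\in\gamma_{k+1}F\}.
\]
We think of the elements of $\Omega(\A)$ as approximate spheres.

\begin{lem}\label{lem:top}
Assume that $\A_Z$ is split for every proper flat $Z$.
\begin{enumerate}
\item For $2\leq m<k$, we have
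\[
\gr_m(G_\A)\cong\bigoplus_{Z\neq\hat1}\gr_m(G_{\A_Z})^Z,\qquad N_k(\A)/\Ntop(\A)\cong\bigoplus_{Z\neq\hat1}N_k(\A_Z)^Z.
\]
\item If $\A$ itself is split, then $\Ntop(\A)=0$.
\item Let $\B=\A_Z$ for a proper flat $Z$. Suppose that a nonzero homomorphism $\eta\colon\Omega(\B)\to\ZZ/p$ vanishes on $\Pi_{k+1}(\B)$ and on the image of $\Omega(\A)$. Then $p$ divides $|\Ntop(\A)|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $n\leq m\leq k$, let $\overline D_{n,m}$ be the image of $D_{n,m}(\A)$ when the top components are deleted. Nothing is deleted if $m<k$, and nothing is deleted from $\pp_n$ if $n<k$. Put $D'_{n,m}=\bigoplus_{Z\neq\hat1}D_{n,m}(\A_Z)^Z$. We claim that $\overline D_{n,m}=D'_{n,m}$.

The inclusion $\overline D_{n,m}\subset D'_{n,m}$ follows from (D4). The relations $\overline D$ satisfy (D2). So do the relations $D'$, because each $D_{n,m}(\A_Z)$ is graded. For $n=m$ the claim follows from (D1). For $n<m$, induction on $m-n$ shows that $\overline D_{n,m}$ and $D'_{n,m}$ have the same $\dom$ and the same $\ind$. Since one contains the other, they are equal. The claim and (D3) give~(1).

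For (2), the relation $D_{n,k}$ is graded, and $\pp_n^{\hat1}=0$ for $n<k$. So the top component of $\im D_{n,k}$ lies in $\ind D_{n,k}=\im D_{n+1,k}$. Iterating, the top component of $\im D_{2,k}$ lies in $\rr_k$.

For (3), suppose that $\nu=|\Ntop(\A)|$ is prime to $p$. We show by descending induction on $n\leq k+1$ that $\eta$ vanishes on $\Omega(\B)\cap\Pi_n(\B)$; the case $n=2$ is then a contradiction. Let $u$ belong to this group, with $n\leq k$, and let $a\in\pp_n(\B)\subset\pp_n(\A)$ be a leading term. Then $(a,0)\in D_{n,k}(\B)\subset D'_{n,k}$. By the claim, $(a,b)\in D_{n,k}(\A)$ for some $b\in\ff_k^{\hat1}$, and by (D1) we may take $b=0$ if $n=k$. We have $\nu b\in\rr_k$, so $(\nu a,0)\in D_{n,k}(\A)$ by (D1) and (D2). Thus $\nu a$ is a leading term of some $u'\in\Omega(\A)$. The image of $u'$ differs from $u^\nu$ by an element of $\Omega(\B)\cap\Pi_{n+1}(\B)$. Hence $\nu\,\eta(u)=0$.
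\end{proof}

\section{Supersolvable subarrangements and the degree of a sphere}\label{sec:degree}

\subsection{Definition of the degree}

Let $S$ be a polyhedral complex. The simplices of its barycentric subdivision $S'$ are the chains of cells $\sigma_0<\dots<\sigma_q$. A \emph{system} on $S$ in a vector space $W$ is a family of nonempty supersolvable arrangements $\A_\sigma\subset\PP(W)$, with $\A_\sigma\subset\A_\tau$ whenever $\sigma$ is a face of $\tau$. Let $\A$ be an arrangement containing all the $\A_\sigma$.

A \emph{filling} of a map $s\colon S^2\to M(\A)$ is a map $\Psi\colon S\times D^3\to W^*\setminus0$ which equals $s$ on each $\{x\}\times S^2$ and satisfies
\[
\Psi\bigl((\sigma_0<\dots<\sigma_q)\times D^3\bigr)\subset M(\A_{\sigma_0}).
\]
Complements of supersolvable arrangements are aspherical~\cite{FR,Ter}. So fillings can be built simplex by simplex, and they are unique up to homotopy.

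Suppose that $\dim W=j\geq3$ and that $S$ is an oriented sphere of dimension $2j-4$. A filling then induces a map from the join $S*S^2=S^{2j-1}$ to $W^*\setminus0$. We call its degree $\deg s$. This integer is invariant under free homotopy, and it is constant when $s$ is transported along a path of arrangements with constant matroid.

\subsection{Extension to approximate spheres}\label{sec:approx}

Fix $k\geq j$. Let $M$ be a pointed connected space with fundamental group $G$. Let $C$ be the singular chain complex of its universal cover, and $I\subset\ZZ G$ the augmentation ideal. Put $a_i=\max(k+1-i,1)$ and
\[
L_i=\{c\in I^{a_i}C_i\mid\partial c\in I^{a_{i-1}}C_{i-1}\},\qquad Q(M)=C/L.
\]
The complex $Q(M)$ is functorial in $M$, and it maps naturally to $C/IC=C_*(M)$. A $\ZZ G$-linear chain homotopy between chain maps preserves $L$, since $a_{i+1}\leq a_i$. So the homology of $Q(M)$ can be computed from any CW model.

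\begin{lem}\label{lem:acyclic}
If $\A$ is supersolvable of rank at most $k$, then $H_i(Q(M(\A)))=0$ for $i>0$.
\end{lem}

\begin{proof}
Use a minimal model. It has dimension at most $k$ and satisfies $\partial C_i\subset IC_{i-1}$, so $Q_i=C_i/I^{k+1-i}C_i$. Give $I^nC_i/I^{n+1}C_i$ the weight $n+i$. The associated graded complex is the part of weight at most $k$ of $\gr(\ZZ G)\otimes H_*(M(\A))$, with the differential induced by the comultiplication of $H_*(M(\A))$; see~\cite[Thms.~A and~E]{PS10}.

For a supersolvable arrangement, $\gr G$ is torsion-free~\cite{FR} and equal to $\hh$~\cite{JP}. The surjection $U(\hh)\to\gr(\ZZ G)$ is a rational isomorphism~\cite{Qui} with torsion-free source, hence an isomorphism. So the graded complex is the Koszul complex of the Orlik--Solomon algebra. This algebra is Koszul over every field~\cite{BZ,SY}. The complex is thus exact in each positive weight over every field, and therefore over $\ZZ$.
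\end{proof}

Take the base point in $M(\A)$, and let $c\in Q_2(M(\A))$ be a cycle. A \emph{chain filling} of $c$ assigns to each simplex $\Delta=(\sigma_0<\dots<\sigma_q)$ an element $\varphi(\Delta)\in Q_{q+3}(M(\A_{\sigma_0}))$ such that
\[
\partial\varphi(\Delta)=c\quad(q=0),\qquad\partial\varphi(\Delta)=\varphi(\partial\Delta)\quad(q>0).
\]
Here all terms are mapped to $Q(M(\A_{\sigma_0}))$. By Lemma~\ref{lem:acyclic} and the method of acyclic carriers, chain fillings exist and are unique up to chain homotopy. The image of $\varphi([S])$ in the singular chains of $W^*\setminus0$ is a $(2j-1)$-cycle. Its class defines a homomorphism
\[
\deg\colon H_2(Q(M(\A)))\longrightarrow\ZZ.
\]
A filling of a sphere lifts to the universal covers and gives a chain filling. So, with suitable orientations, this extends the previous degree. In particular, the degree is additive on $\pi_2(M(\A))$.

The Hurewicz map $\Pi\to C_2(\wt P)$ to cellular chains sends $\Pi_n$ into $I^{n-2}C_2(\wt P)$. The boundary of the image of $u$ is the vector of Fox derivatives of $\partial u$, which lies in $I^kC_1(\wt P)$ when $u\in\Omega(\A)$. We obtain a natural homomorphism
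\begin{equation}\label{eq:hur}
\Omega(\A)\longrightarrow H_2(Q(M(\A))).
\end{equation}
It vanishes on $\Pi_{k+1}$, and it sends an element of $\pi_2(P)$ to the class of that sphere.

\subsection{Systems of local points}\label{sec:local}

A choice of \emph{frames} on $S$ is a family $g=(g_x)$ of elements of $\GL(W)$, indexed by the vertices of $S$. A \emph{local point} carried by a cell $\sigma$ is a rational map $\alpha$ from the variety of frames to $\PP(W)$ such that $\alpha(g)$ depends only on the frames at the vertices of $\sigma$, and $\alpha(hg)=h\,\alpha(g)$ for $h\in\GL(W)$. A column of $g_x$ is an example.

A finite set of local points has a generic matroid. We call frames \emph{generic} if all the points are defined there and have this matroid. Generic frames form a connected Zariski open set. A \emph{system of local points} is a family of finite sets $\A_\sigma$ of local points carried by $\sigma$ which is a system for generic frames.

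Every finite set of local points is contained in such a system. Indeed, given finitely many points carried by $\sigma$, choose among them a basis $\beta_1,\dots,\beta_r$ of their span, and let $W_i$ be the span of $\beta_1,\dots,\beta_i$. For $i=r,\dots,2$ in turn, add the intersections of $W_{i-1}$ with the lines joining two of the points in $W_i\setminus W_{i-1}$. The new points are local and carried by $\sigma$, and the $W_i$ become a maximal chain of modular flats. It remains to apply this to the cells in order of increasing dimension, starting with at least one point at each vertex.

The following result is proved in the Appendix.

\begin{propo}\label{prop:sphere}
For each $j\geq3$ there is a polyhedral sphere $S_j$ of dimension $2j-4$ with the following property. For every system of local points $(\A_\sigma)$ on $S_j$ in $\CC^j$, and generic frames, some sphere in $M(\bigcup_\sigma\A_\sigma)$ has degree one.
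\end{propo}

\section{Examples in every degree}\label{sec:examples}

\subsection{Definition of the examples}\label{sec:def}

Fix $k>j\geq3$ and $S=S_j$. Let $E=W\oplus V$, with $\dim W=j$ and $\dim E=k$, and let $\pi\colon E\to W$ be the projection. We identify $W^*$ with the annihilator of $V$. Write $\Stab(W)$ and $\Fix(W)$ for the subgroups of $\GL(E)$ which preserve $W$ and fix it pointwise, respectively.

Let $Y$ be a finite simplicial complex. Let $X$ be the join $Y*S$, subdivided along its middle level $Y\times S$. Its cells are those of $Y$, $S$ and $Y\times S$, and the two halves of each join $\tau*\sigma$. Topologically, $X$ is obtained from $Y\times\Cone(S)$ by collapsing $Y\times S$ onto $S$ at the base of the cone. Every cell not contained in $S$ lies above a simplex of $Y$. We call the vertices outside $S$ \emph{outer}.

Consider frames $g_x\in\GL(E)$ at the vertices of $X$. Let $h\in\Stab(W)$ act on them by left multiplication, by $h$ at the outer vertices and by $h|_W\oplus1$ at the vertices of $S$. A \emph{special point} carried by $\sigma$ is a rational map from the frames to $\PP(E)$ which depends only on the frames at the vertices of $\sigma$ and is $\Stab(W)$-equivariant. If $\sigma$ does not meet $S$, we also require it to be $\GL(E)$-equivariant. Examples are the columns of $g_x$ for $x$ outer, and their images under $\pi$ for $x\in S$.

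The procedure of Section~\ref{sec:local} enlarges any finite set of special points to a \emph{special system} $(\A_\sigma)$, and it does not enlarge the field of definition. Fix such a system. Put $\A=\bigcup_\sigma\A_\sigma$, let $\M$ be its generic matroid, and let $\B$ be the flat of the points with values in $\PP(W)$. If $\sigma\subset S$, then the points of $\A_\sigma$ are fixed by $\Fix(W)$, so $\A_\sigma\subset\B$. If $\sigma$ does not meet $S$, then $\A_\sigma\cap\B=\emptyset$.

We now twist. Let $\wt Y\to Y$ be a regular covering with group $\Gamma$. We assume that it is \emph{fine}, meaning that it is trivial over every union of $k$ combinatorial balls of radius $2k$. This holds for any triangulation of small enough mesh. Let $\wt X$ be built from $\wt Y$ and $S$ as above. The group $\Gamma$ acts trivially on $S$ and freely on the other cells of $\wt X$. Let $\rho\colon\Gamma\to\GL(V)\subset\Fix(W)$ be a representation. \emph{Twisted frames} are frames on $\wt X$ with $g_{\delta x}=\rho(\delta)g_x$ for all $\delta\in\Gamma$ and all outer $x$.

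Evaluating $\A_\sigma$ on the frames of a lift $\wt\sigma$ gives an arrangement $\A_{\wt\sigma}\subset\PP(E)$, and $\A_{\delta\wt\sigma}=\rho(\delta)\A_{\wt\sigma}$. Since $\pi\rho(\delta)=\pi$, the image in $\PP(W)$ of a point $\alpha\in\A_\sigma$ does not depend on the lift. It does not depend on $\sigma$ either, because any two cells can be lifted by a common section. These images form an arrangement $\A^\rho\subset\PP(W)$, and we write $\B^\rho$ for the part indexed by $\B$. The complement $M(\A^\rho)\subset W^*$ is contained in every $M(\A_{\wt\sigma})$, and $\Gamma$ fixes it pointwise.

\begin{lem}\label{lem:twist}
For twisted frames in a dense Zariski open set, the following hold.
\begin{enumerate}
\item Each $\A_{\wt\sigma}$ has its generic matroid, and the matroid of $\A^\rho$ is the truncation of $\M$ to rank $j$.
\item Some sphere in $M(\B^\rho)$ has degree one for the system $(\A_\sigma)_{\sigma\subset S}$ in $W$.
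\item If $Z$ is a flat of $\M$ of rank less than $k$, then $\A^\rho_Z$ is a generic projection of a realization of $\M|Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $\rho$ is trivial. Acting on the frames by an element of the unipotent group $\Hom(V,W)\subset\Fix(W)$ moves all the points by that element. This amounts to replacing $\ker\pi$ by an arbitrary complement of $W$. So $\pi$ is generic for generic frames.

In general, a section of the covering over a subcomplex $Y_0$ turns twisted frames into ordinary frames on the vertices which lie in $S$ or above $Y_0$. All ordinary frames arise in this way. By fineness, any $k$ cells can be lifted by one section. So any $k$ points have the same dependencies as in the untwisted case, which proves~(1).

(2) Fix twisted frames $g$ satisfying (1). A vertex $x$ in $S$ or in the middle level has a projection $\bar x\in S$. Given frames $t$ on $S$ with values in $\GL(W)$, replace $g_x$ by $(t_{\bar x}\oplus1)g_x$ at all these vertices. The result is again a family of twisted frames. Each point of $\B$ is carried by a cell meeting $S$, and the vertices of such a cell project into one cell of $S$. As a function of $t$, each point of $\B^\rho$ is therefore a local point on $S$.

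Enlarge these to a system of local points which contains $\A_\sigma$ at each cell $\sigma\subset S$. For generic $t$, Proposition~\ref{prop:sphere} gives a sphere of degree one, and its filling is also a filling for $(\A_\sigma)$. By (1), the matroid of $\B^\rho$ at $t=1$ is the generic one. So we can transport the sphere to $t=1$.

(3) Choose a basis $\alpha_1,\dots,\alpha_r$ of $Z$, with $r<k$, and cells $\sigma_i$ carrying the $\alpha_i$. Let $\alpha\in Z\setminus\B$ be carried by $\sigma$. We claim that $\sigma$ shares an outer vertex with some $\sigma_i$. If not, work with untwisted frames, and multiply the frames at the outer vertices of $\sigma$ by $h\in\Fix(W)$. This moves $\alpha$ by $h$ and does not move the $\alpha_i$. So the span of the $\alpha_i$ contains the $\Fix(W)$-orbit of $\alpha$. This orbit is $\PP(E)\setminus\PP(W)$, which contradicts $r<k$.

Hence all the points of $Z\setminus\B$ are carried above a union $Y_0$ of at most $r$ balls of radius~$2$. Choose a section over the union $Y_1$ of the concentric balls of radius $2k$, and use it to evaluate these points in $\PP(E)$. The points of $Z\cap\B$ have values in $\PP(W)$ which need no choice of lift. We obtain a configuration in $\PP(E)$ which projects onto $\A^\rho_Z$.

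Take any $k$ of its points, and add to $Y_0$ the simplices below their cells. The components of this union which meet $Y_0$ lie in $Y_1$, and the covering is trivial over the others. So the section over $Y_0$ extends to the whole union. As in (1), the $k$ points have the dependencies prescribed by $\M$. Thus the configuration realizes $\M|Z$, and $\pi$ is generic for it by~(1).
\end{proof}

\subsection{An obstruction modulo $p$}

We now take $\Gamma=\ZZ/p$, and a representation $\rho$ of dimension $d=k-j$ without nonzero fixed vectors. Let $Y$ be a lens space $S^{2d+1}/\Gamma$, with a triangulation for which the covering is fine. Choose twisted frames as in Lemma~\ref{lem:twist}.

\begin{propo}\label{prop:obstruction}
For every cycle $c\in Q_2(M(\A^\rho))$, the degree of $c$ for the system $(\A_\sigma)_{\sigma\subset S}$ in $W$ is divisible by $p$.
\end{propo}

\begin{proof}
Choose a chain filling of $c$ on $S$, using the complements of the $\A_\sigma$ inside $W^*$. It is fixed by $\Gamma$, as is $c$. The group $\Gamma$ acts freely on the remaining simplices of $\wt X'$. So Lemma~\ref{lem:acyclic} lets us extend it, one orbit at a time, to an equivariant chain filling for the system $(\A_{\wt\sigma})$ in $E$. Here we use that these arrangements have rank at most $k$.

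Map this filling to singular chains. The image of $c$ bounds a $3$-chain in $W^*\setminus0$, since $j\geq3$. Subtracting this chain from the value at each vertex, we obtain an equivariant chain map of pairs
\[
\varphi\colon\bigl(C_*(\wt X'),\,C_*(S')\bigr)\longrightarrow\bigl(C_{*+3}(E^*\setminus0),\,C_{*+3}(W^*\setminus0)\bigr).
\]
It induces maps in Borel equivariant cohomology, which we take with coefficients in $\ZZ/p$. Let $\theta$, $\omega$ and $z$ generate $H^{2j-1}(W^*\setminus0)$, $H^{2j-4}(S)$ and $H^{2d}(\Gamma)$ respectively. Since $\Gamma$ acts trivially on $S$ and on $W^*$, we have
\[
\varphi^*(z\times\theta)=\pm(\deg c)\,z\times\omega\in H^{2d+2j-4}_\Gamma(S).
\]

The coboundary of $z\times\theta$ lies in $H^{2k}_\Gamma(E^*\setminus0,\,W^*\setminus0)$. This pair retracts equivariantly to $(S^{2k-1},S^{2j-1})$, and $\Gamma$ acts freely outside the smaller sphere. So the group is the cohomology of a quotient pair of dimension $2k-1$, and it vanishes.

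On the other hand, the coboundary of $z\times\omega$ lies in
\[
H^{2d+2j-3}_\Gamma(\wt X,S)=H^{2d+2j-3}\bigl(Y\times(\Cone(S),S)\bigr)\cong H^{2d}(Y).
\]
There it equals $\pm z|_Y$, which is nonzero. By naturality, $\deg c\equiv0\pmod p$.
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $K\subset\CC$ be a field, $p$ a prime, and $d=[K(\zeta_p):K]$.
\begin{enumerate}
\item For $k\leq d+2$, the $p$-torsion of $\gr_k(G_\A)$ is that of $\hh_k$ for every arrangement $\A$ defined over $K$. In particular, it is determined by the intersection lattice.
\item For every $k\geq d+3$, there are line arrangements $\A^+$ and $\A^-$ defined over $K$, with isomorphic intersection lattices, such that $\gr_n(G_{\A^+})\cong\gr_n(G_{\A^-})$ for all $n<k$, and
\[
|\Tors\gr_k(G_{\A^+})|=\nu\cdot|\Tors\gr_k(G_{\A^-})|
\]
for an integer $\nu$ divisible by $p$.
\end{enumerate}
\end{thm}

\begin{proof}
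Part (1) is Proposition~\ref{prop:range}. For (2), put $j=k-d\geq3$. Let $\rho$ be the representation of $\ZZ/p$ on the $K$-vector space $K(\zeta_p)$ by multiplication by $\zeta_p$, and let $V$ be its complexification. It has dimension $d$ and no nonzero fixed vector. Take $Y$ as in Proposition~\ref{prop:obstruction}. Choose a special system over $K$ which contains all the columns of the frame at some outer vertex, so that $\M$ has rank $k$.

The $K$-points of $\GL(E)$ are Zariski dense. So we can choose generic untwisted frames over $K$, giving a realization $\A^1\subset\PP(E)$ of $\M$. We can also choose twisted frames over $K$ as in Lemma~\ref{lem:twist}, giving $\A^2=\A^\rho$. These two arrangements have the same combinatorics.

By Lemmas~\ref{lem:split} and~\ref{lem:twist}(3), both satisfy the hypothesis of Lemma~\ref{lem:top}. Moreover $\A^1$ is split, so $\Ntop(\A^1)=0$. Let $\eta\colon\Omega(\B^\rho)\to\ZZ/p$ be the map~\eqref{eq:hur} followed by the degree modulo $p$. It vanishes on $\Pi_{k+1}(\B^\rho)$. It vanishes on the image of $\Omega(\A^2)$ by Proposition~\ref{prop:obstruction}. It is nonzero by Lemma~\ref{lem:twist}(2). By Lemma~\ref{lem:top}(3), the integer $\nu=|\Ntop(\A^2)|$ is divisible by $p$.

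It remains to cancel the contributions of the proper flats, which may differ for $\A^1$ and $\A^2$. Let $\mu_Z=\mu(Z,\hat1)$ be the M\"obius function of the lattice of flats of $\M$. Lemmas~\ref{lem:split} and~\ref{lem:top}(1), with M\"obius inversion, give for $i=1,2$:
\begin{equation}\label{eq:mobius}
\sum_Z\mu_Z\,[\gr_n(G_{\A^i_Z})]=0\quad(2\leq n<k),\qquad\prod_Z|N_k(\A^i_Z)|^{\mu_Z}=|\Ntop(\A^i)|.
\end{equation}
The first identity takes place in the Grothendieck group of finitely generated abelian groups under direct sum, where equal classes come from isomorphic groups.

Form the product arrangement with $|\mu_Z|$ factors $\A^1_Z$ for each $Z$ with $\mu_Z>0$, and $|\mu_Z|$ factors $\A^2_Z$ for each $Z$ with $\mu_Z<0$. Let $\A^+$ be a generic projection of it to dimension three, over $K$. Define $\A^-$ in the same way, with $1$ and $2$ exchanged. These two line arrangements have isomorphic intersection lattices. Since $\gr_n$ and $N_k$ are additive under products, \eqref{eq:mobius} gives $\gr_n(G_{\A^+})\cong\gr_n(G_{\A^-})$ for $n<k$, and $|N_k(\A^-)|=\nu\,|N_k(\A^+)|$. We conclude by~\eqref{eq:order}.
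\end{proof}

\begin{cor}
The $p$-torsion of $\gr_k(G_\A)$ is combinatorially determined among complex arrangements if and only if $k\leq3$, and among rational arrangements if and only if $k\leq p+1$. For odd $p$, it is combinatorially determined among real arrangements if and only if $k\leq4$.
\end{cor}

\begin{cor}
For every $k\geq4$, the intersection lattice of a rational line arrangement and the groups $\gr_1(G_\A),\dots,\gr_{k-1}(G_\A)$ together do not determine $\gr_k(G_\A)$.
\end{cor}

\begin{cor}
Let $\Sigma$ be a finite set of pairs $(p,k)$ with $k\geq[K(\zeta_p):K]+3$, and let $r\geq2$. There are $r$ lattice-isomorphic line arrangements over $K$ such that, for every $(p,k)\in\Sigma$, the $p$-torsion subgroups of their $k$-th LCS quotients have pairwise different orders. In particular, for every prime $p$ there are arbitrarily many lattice-isomorphic rational line arrangements whose groups have pairwise non-isomorphic pro-$p$ completions.
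\end{cor}

\begin{proof}
To a lattice-isomorphic pair attach the vector in $\ZZ^\Sigma$ whose $(p,k)$-coordinate is the difference of the $p$-adic valuations of the orders of $\Tors\gr_k$. These vectors add under products. By Theorem~\ref{thm:main}, each coordinate is nonzero for some pair. So a suitable product $(\mathcal C^+,\mathcal C^-)$ of such pairs has no zero coordinate. Take generic projections of $(\mathcal C^+)^i\times(\mathcal C^-)^{r-i}$ for $i=1,\dots,r$. The last assertion holds because the pro-$p$ completion determines $\gr_k\otimes\ZZ_p$.
\end{proof}

\begin{rmk}
Our arrangements are far larger than the $13$-line pair of~\cite{AGV}, and we have not tried to count their lines. We do not know whether a single pair can have different torsion in infinitely many degrees.
\end{rmk}

\section{Appendix: spheres of degree one}

We prove Proposition~\ref{prop:sphere} by induction on $j$. The inductive step uses Lemma~\ref{lem:twist}, which relies on the proposition only for the previous value of $j$.

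Both steps begin with a degeneration. Let $t(\eps)=(t_x(\eps))$, $\eps>0$, be invertible matrices whose entries are finite linear combinations of real powers of $\eps$. Expanding in $\eps$ shows that a local point $\alpha$ has a limit
\[
\alpha^0(h)=\lim_{\eps\to0}\alpha(t(\eps)h),
\]
which is a rational function of the frames $h$. For generic $h$, the frames $t(\eps)h$ are generic when $\eps$ is small, and $\alpha(t(\eps)h(\eps))\to\alpha^0(h)$ whenever $h(\eps)\to h$.

Suppose that the limits of the points of each $\A_\sigma$ lie in $\A^0_\sigma$, for a system $(\A^0_\sigma)$ which has a sphere of degree one. By compactness, this sphere and its filling also serve for $(\A_\sigma)$ at the frames $t(\eps)h$, for small $\eps$. They can then be transported to all generic frames. So it suffices to find such a system $(\A^0_\sigma)$.

\subsection{The case $j=3$}

Let $e_1,\dots,e_4$ span $\CC^3$, with sum zero. Let $S_3$ be the boundary of the truncated tetrahedron. Its vertices are the ordered pairs $(a,b)$ of distinct elements of $\{1,2,3,4\}$. It has a triangle for each index $a$, formed by the pairs with first entry $a$, and a hexagon for each triple, formed by the pairs in that triple. Let $I(\sigma)$ be the set of first entries of the vertices of $\sigma$. The sets $\A^0_\sigma=\{e_a\mid a\in I(\sigma)\}$ form a system.

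\smallskip
\emph{The degeneration.} For each vertex $x=(a,b)$, choose a third index $c$. Let $t_x(\eps)$ be diagonal in the basis $(e_a,e_b,e_c)$, with entries $\eps^{l_x},\eps^{m_x},\eps^{n_x}$, where $l_x<m_x<n_x$. We take the $36$ exponents to be linearly independent over $\QQ$. We claim that $\alpha^0\in\A^0_\sigma$ whenever $\alpha$ is carried by $\sigma$.

Suppose that $\sigma$ lies in the triangle $a$. Let $u$ be a transvection $v\mapsto v+f(v)e_a$, with $f(e_a)=0$. Then $t_x^{-1}ut_x\to1$ for every vertex $x$ of $\sigma$, and so $u\alpha^0=\alpha^0$. Since this holds for all such $u$, we get $\alpha^0=e_a$.

Suppose next that $\sigma$ lies in a hexagon. For each of its vertices $x$, define $t'_x$ like $t_x$, but with the third index taken in the triple of the hexagon. Then $t_x=u_xt'_xu_x^{-1}$, where $u_x$ is upper unitriangular in the corresponding basis, and $t_x'^{-1}u_xt'_x\to1$. So replacing $t$ by $t'$ only changes the variable $h$ in $\alpha^0$. All the $t'_x$ are diagonal in the basis of the hexagon.

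In this basis, write $\alpha=(P_1:P_2:P_3)$, where the $P_i$ are polynomials with no common factor. By equivariance, the nonzero $P_i$ are weight vectors of distinct weights for the diagonal torus acting on all the frames at once. The substitution $h\mapsto t'h$ multiplies each monomial by a power of $\eps$. By independence of the exponents, this power determines the weight of the monomial. So no power of $\eps$ occurs in two different $P_i$, and $\alpha^0$ is one of the three basis points. The edge joining $(a,b)$ to $(b,a)$ lies in two hexagons, so for this edge $\alpha^0\in\{e_a,e_b\}$. The claim follows.

\smallskip
\emph{The sphere.} The limit arrangement consists of four generic lines, and we use a sphere of the kind described by Hattori~\cite{Hat}. Identify $(\CC^3)^*$ with $\{z\in\CC^4\mid\sum z_a=0\}$ by $z_a=z(e_a)$, and let $T\cong\RR^3$ be its real part. Define $\xi\colon S_3'\to T\setminus0$ by sending the barycenter of $\sigma$ to the orthogonal projection of the indicator vector of $I(\sigma)$, and extending linearly. On the simplex $\sigma_0<\dots<\sigma_q$ we have $\xi_a>0$ for $a\in I(\sigma_0)$. The map $\xi$ is simplicial onto the subdivided boundary of a tetrahedron centered at $0$, and each triangle has exactly one preimage. So $\xi$ has degree $\pm1$.

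Let $S^2$ be the unit sphere of $T$. At most two coordinates of a point $y\in S^2$ vanish. By a partition of unity, there is a map $\chi\colon S^2\to T$ with $\chi_a(y)>0$ whenever $y_a=0$. Then $s(y)=\chi(y)+iy$ avoids the four hyperplanes, and
\[
\Psi(x,ry)=(1-r)\,\xi(x)+r\,\chi(y)+iry\qquad(0\leq r\leq1)
\]
is a filling of $s$. Shrinking $\chi$ to $0$ deforms the induced map on $S_3*S^2$ to the join of $\xi$ and the identity. Hence $\deg s=\pm1$.

\subsection{From $j$ to $j+1$}

Use the notation of Section~\ref{sec:def} with $\dim V=1$. Let $Y$ be a polygon with so many sides that its universal covering, with group $\Gamma=\ZZ$, is fine. Then $X=Y*S_j$ is a sphere of dimension $2j-2$. We put $S_{j+1}=X$.

\smallskip
\emph{The degeneration.} Put $c(\eps)=1_W\oplus\eps$. Take $t_x=c(\eps)$ for $x\in S$, and $t_x=1$ for outer $x$. We check that the limit $\alpha^0$ of a local point on $X$ is a special point, carried by the same cell. If this cell does not meet $S$, then $\alpha^0=\alpha$. In general, write the frames as $(g_S,g_{\mathrm{out}})$. The limit is $\GL(W)$-equivariant, since $\GL(W)$ commutes with $c(\eps)$. For $u\in\GL(V)$ or $u\in\Hom(V,W)$, we have
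\[
u\,\alpha^0(g_S,g_{\mathrm{out}})=\lim_{\eps\to0}\alpha\bigl(u\,c(\eps)g_S,\,ug_{\mathrm{out}}\bigr)=\alpha^0(g_S,ug_{\mathrm{out}}).
\]
In the first case $u$ only rescales $\eps$, and in the second case $c(\eps)^{-1}u\,c(\eps)\to1$. These three subgroups generate $\Stab(W)$. It is therefore enough to find a sphere of degree one for an arbitrary special system $(\A_\sigma)$ on $X$, with generic frames.

\smallskip
\emph{The sphere.} For $\lambda\in\CC^*$, let $\rho_\lambda$ send the generator of $\Gamma$ to $\lambda\in\GL(V)$. By fixing a lift of each vertex, we identify twisted frames with ordinary ones. Let $\mathcal U$ be the set of pairs $(\lambda,g)$ for which Lemma~\ref{lem:twist}(1) holds. It is dense for each fixed $\lambda$. So the required dependencies hold identically in $(\lambda,g)$, and $\mathcal U$ is Zariski open. In particular, $\pi_1(\mathcal U)\to\pi_1(\CC^*)$ is surjective. Choose a loop $(\lambda_t,g_t)$, $0\leq t\leq1$, in $\mathcal U$ such that $\lambda_0=1$, the frames $g_0$ are generic, and $\lambda_t$ winds once around $0$.

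At $t=0$, Lemma~\ref{lem:twist}(2) gives a sphere in $M(\B)$ of degree one on $S$. The map $M(\A)\to M(\B)$ has a homotopy section, because $\B$ is a flat, and $M(\pi\A)\to M(\A)$ is surjective on $\pi_2$. So this sphere is the image of a sphere $s_0$ in $M(\pi\A)\subset W^*$. Transport $s_0$ along the loop to spheres $s_t$ in $M(\A^{\rho_{\lambda_t}})$. Then $s_0$ and $s_1$ both lie in $M(\A)$. We show that their degrees on $X$ differ by $\pm1$. Since the degree is additive, this finishes the proof.

The complements $M(\A_{\wt\sigma})$ form locally trivial families of aspherical spaces over $[0,1]$. So we can build, one orbit of simplices at a time, fillings $\Psi_t\colon\wt X\times D^3\to E^*\setminus0$ of $s_t$ which are continuous in $t$, equivariant for $\rho_{\lambda_t}$, and take values in $W^*$ above $S$. For $t=0,1$ they descend to fillings on $X$.

Write $\Psi=(f,w)\in W^*\oplus V^*$, and pull back to the manifold
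\[
[0,1]\times Y\times\Cone(S)\times D^3,
\]
which has dimension $2j+2$. There $f$ is a function. The component $w$ is a section of a line bundle pulled back from $[0,1]\times Y$. This bundle is trivialized at $t=0$ and $t=1$, and its relative Chern number is $\pm1$ because $\lambda_t$ winds once.

On $[0,1]\times Y\times\partial(\Cone(S)\times D^3)$ we have $w=0$, and hence $f\neq0$. On each sphere $\partial(\Cone(S)\times D^3)$, the degree of $f$ is the degree of $s_0$ on $S$, up to sign; so it is $\pm1$. After a small perturbation, $f^{-1}(0)$ is thus a compact oriented surface which maps to $[0,1]\times Y$ with degree $\pm1$. Its boundary consists of closed curves $C_0$ and $C_1$, lying above $t=0$ and $t=1$. The section $w$ has no zero on this surface.

Counting the preimages of the ray $\{0\}\times\RR_{>0}\subset W^*\oplus V^*$ shows that, for $t=0,1$, the degree of $s_t$ on $X$ is the winding number of $w$ along $C_t$, up to a sign independent of $t$. The difference of the two winding numbers is, up to sign, the relative Chern number of the line bundle on the surface. This is $\pm1$, as required. \qed

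\begin{thebibliography}{ACGM17}

\bibitem[ACGM17]{ACGM}
E.~Artal, J.I.~Cogolludo-Agust\'in, B.~Guerville-Ball\'e, and M.~Marco, \emph{An arithmetic Zariski pair of line arrangements with non-isomorphic fundamental group}, RACSAM \textbf{111} (2017), 377--402.

\bibitem[AGV20]{AGV}
E.~Artal Bartolo, B.~Guerville-Ball\'e, and J.~Viu-Sos, \emph{Fundamental groups of real arrangements and torsion in the lower central series quotients}, Exp. Math. \textbf{29} (2020), 28--35; arXiv:1704.04152.

\bibitem[BZ91]{BZ}
A.~Bj\"orner and G.M.~Ziegler, \emph{Broken circuit complexes: factorizations and generalizations}, J. Combin. Theory Ser. B \textbf{51} (1991), 96--126.

\bibitem[CH22]{CH}
J.~Cirici and G.~Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. \textbf{15} (2022); corrected version, arXiv:1806.03006.

\bibitem[Dol83]{Dol}
A.~Dold, \emph{Simple proofs of some Borsuk--Ulam results}, Contemp. Math. \textbf{19} (1983), 65--69.

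\bibitem[DP03]{DP}
A.~Dimca and S.~Papadima, \emph{Hypersurface complements, Milnor fibers and higher homotopy groups of arrangements}, Ann. of Math. \textbf{158} (2003), 473--507.

\bibitem[Fal88]{Fal}
M.~Falk, \emph{The minimal model of the complement of an arrangement of hyperplanes}, Trans. Amer. Math. Soc. \textbf{309} (1988), 543--556.

\bibitem[FR85]{FR}
M.~Falk and R.~Randell, \emph{The lower central series of a fiber-type arrangement}, Invent. Math. \textbf{82} (1985), 77--88.

\bibitem[Gro71]{SGA}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math., vol.~224, Springer, 1971.

\bibitem[Hat75]{Hat}
A.~Hattori, \emph{Topology of $\CC^n$ minus a finite number of affine hyperplanes in general position}, J. Fac. Sci. Univ. Tokyo \textbf{22} (1975), 205--219.

\bibitem[HL73]{HL}
H.~Hamm and L\^e D\~ung Tr\'ang, \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 317--355.

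\bibitem[JP98]{JP}
M.~Jambu and S.~Papadima, \emph{A generalization of fiber-type arrangements and a new deformation method}, Topology \textbf{37} (1998), 1135--1164.

\bibitem[Koh83]{Koh}
T.~Kohno, \emph{On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces}, Nagoya Math. J. \textbf{92} (1983), 21--37.

\bibitem[Mat06]{Mat}
D.~Matei, \emph{Massey products of complex hypersurface complements}, Adv. Stud. Pure Math. \textbf{43} (2006), 205--219; arXiv:math/0505391.

\bibitem[PS06]{PS06}
S.~Papadima and A.I.~Suciu, \emph{When does the associated graded Lie algebra of an arrangement group decompose?}, Comment. Math. Helv. \textbf{81} (2006), 859--875.

\bibitem[PS10]{PS10}
S.~Papadima and A.I.~Suciu, \emph{The spectral sequence of an equivariant chain complex and homology with local coefficients}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2685--2721; arXiv:0708.4262.

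\bibitem[PoS20]{PoS}
R.D.~Porter and A.I.~Suciu, \emph{Homology, lower central series, and hyperplane arrangements}, Eur. J. Math. \textbf{6} (2020), 1039--1072; arXiv:1906.04885.

\bibitem[Qui68]{Qui}
D.~Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra \textbf{10} (1968), 411--418.

\bibitem[Ran89]{Ran89}
R.~Randell, \emph{Lattice-isotopic arrangements are topologically isomorphic}, Proc. Amer. Math. Soc. \textbf{107} (1989), 555--559.

\bibitem[Ran02]{Ran02}
R.~Randell, \emph{Morse theory, Milnor fibers and minimality of hyperplane arrangements}, Proc. Amer. Math. Soc. \textbf{130} (2002), 2737--2743.

\bibitem[Ryb11]{Ryb}
G.L.~Rybnikov, \emph{On the fundamental group of the complement of a complex hyperplane arrangement}, Funktsional. Anal. i Prilozhen. \textbf{45} (2011), no.~2, 71--85.

\bibitem[Sta75]{Sta}
J.~Stallings, \emph{Quotients of the powers of the augmentation ideal in a group ring}, Knots, groups, and $3$-manifolds, Ann. of Math. Studies, vol.~84, 1975, pp.~101--118.

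\bibitem[Suc01]{Suc01}
A.I.~Suciu, \emph{Fundamental groups of line arrangements: enumerative aspects}, Contemp. Math. \textbf{276} (2001), 43--79.

\bibitem[Suc26]{Suc26}
A.I.~Suciu, \emph{Profinite completions and cohomology jump loci}, preprint (2026), arXiv:2609.38675.

\bibitem[SY97]{SY}
B.~Shelton and S.~Yuzvinsky, \emph{Koszul algebras from graphs and hyperplane arrangements}, J. London Math. Soc. \textbf{56} (1997), 477--490.

\bibitem[Ter86]{Ter}
H.~Terao, \emph{Modular elements of lattices and topological fibration}, Adv. Math. \textbf{62} (1986), 135--154.

\end{thebibliography}

\end{document}
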